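\documentclass[12pt]{amsart}
\title[Linearization under uniform conformal geometry]{Global linearization of torus diffeomorphisms with uniform conformal geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\cG{{\mathcal G}}
\newcommand\id{\operatorname{id}}
\newcommand\Diff{\operatorname{Diff}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
The Herman--Yoccoz linearization theorem is extended to tori of all dimensions for diffeomorphisms that preserve a measurable bounded conformal structure. If such a map is of class $\mathcal C^s$ and its rotation vector is Diophantine of type $\tau<s-1$, then it is conjugate to a translation by a diffeomorphism of class $\mathcal C^r$ for every $r<s-\tau$. No closeness to a translation is assumed, and the loss of derivatives cannot be reduced in general. In particular, a quasiconformal, bi-Lipschitz, or $\mathcal C^1$ conjugacy between a smooth diffeomorphism and a Diophantine translation is smooth.
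\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:Intro}

\noindent
The classical theory of circle diffeomorphisms with irrational rotation number has two parts. A.~Denjoy~\cite{De32} showed that a $\mathcal C^2$-diffeomorphism of this kind has no wandering intervals, and so is topologically conjugate to a rotation. M.~Herman~\cite{He79} and J.-C.~Yoccoz~\cite{Yo84} showed that the conjugacy is smooth if the map is smooth and its rotation number is Diophantine.

We say that $\alpha\in\R^d$ has \emph{type} $\tau$ if there exists $\gamma>0$ with
$$
\|m\cdot\alpha\|_\Z\geq\gamma|m|^{-\tau}\quad{\rm for\ all}\ m\in\Z^d\setminus\{0\},
$$
where $\|\cdot\|_\Z$ is the distance to the nearest integer. Such vectors are called \emph{Diophantine}. Necessarily $\tau\ge d$, and almost every vector has type $\tau$ for all $\tau>d$. In finite smoothness, the second part of the theory takes the following form, due to Y.~Katznelson and D.~Ornstein.

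\begin{theorem}\cite{KO89}\label{T:KO}
An orientation preserving $\mathcal C^s$-diffeomorphism of the circle whose rotation number has type $\tau<s-1$ is conjugate to a rotation by a diffeomorphism of class $\mathcal C^r$ for every $r<s-\tau$.
\end{theorem}

On the torus $\T^d=\R^d/\Z^d,\ d\ge2$, smooth linearization is available for maps close to a Diophantine translation; see~\cite{Ar61,He79,Ka16}. It fails without closeness. M.~Herman~\cite{He83} gave analytic diffeomorphisms of $\T^2$ with Diophantine rotation vector that are not conjugate to a translation. Also, P.~McSwiggen~\cite{Mc93,Mc95} constructed $\mathcal C^{d+1-\eps}$-diffeomorphisms of $\T^d$ that are semiconjugate to minimal translations and have wandering domains. A global theorem therefore needs an additional hypothesis.

\subsection{Uniformly quasiconformal automorphisms}
A.~Norton and D.~Sullivan~\cite{NS96} asked which geometric conditions force a semiconjugacy to a minimal translation to be a homeomorphism. The conditions they studied are conformal: an invariant conformal structure, or uniform geometry of wandering domains. Further results on wandering domains with controlled geometry are due to F.~Kwakkel and V.~Markovic~\cite{KM10}, A.~Navas~\cite{Na18}, and S.~Merenkov~\cite{Me19,Me21}. All of these belong to the first, topological, part of the theory. The second part leads to the following question.

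\begin{question}[see B.~Fayad, R.~Krikorian~\cite{FK18}]\label{Q:FK}
Suppose that a smooth diffeomorphism of $\T^d$ is topologically conjugate to a Diophantine translation. Is the conjugacy smooth?
\end{question}

A variant for semiconjugacies is~\cite[Question~2]{WY18}. The local theory gives a positive answer to Question~\ref{Q:FK} if the conjugacy is already known to have a large number of derivatives, depending on $\tau$ and $d$. We are not aware of an earlier answer even for $\mathcal C^1$ conjugacies.

In this paper we show that uniform conformal geometry restores both parts of the one-dimensional theory. Let $f$ be a diffeomorphism of $\T^d$ homotopic to the identity, and let $F$ be its lift to $\R^d$. We call $\alpha$ a \emph{rotation vector} of $f$ if $F^n(x)/n\to\alpha$ for some $x$. We denote by $R_\alpha$ the translation by $\alpha$. The main result is the following; see Section~\ref{S:Prelim} for conformal structures and quasiconformal maps.

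\begin{theorem}\label{T:main}
Let $d\ge2$, and let $f\in\Diff^s(\T^d)$ be homotopic to the identity and have a rotation vector $\alpha$ of type $\tau$, where $\tau+1<s\le\infty$. If $f$ preserves a measurable bounded conformal structure on $\T^d$, then
$$
h\circ f=R_\alpha\circ h,
$$
where $h$ is a diffeomorphism of class $\mathcal C^r$ for every $r<s-\tau$.
\end{theorem}

The exponents are those of Theorem~\ref{T:KO}. For almost every $\alpha$ the requirement is $s>d+1$. An example in Section~\ref{S:Ex} shows that the loss of $\tau$ derivatives cannot be reduced in general.

The conformal hypothesis is also necessary. Thus it characterizes linearizable maps, and Question~\ref{Q:FK} has a positive answer for quasiconformal conjugacies.

\begin{corollary}\label{C:char}
Let $f\in\Diff^\infty(\T^d),\ d\ge2$, be homotopic to the identity and have a Diophantine rotation vector $\alpha$. The following are equivalent.
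\begin{enumerate}
\item[(i)] $f$ is conjugate to $R_\alpha$ by a $\mathcal C^\infty$-diffeomorphism.
\item[(ii)] $f$ is conjugate to $R_\alpha$ by a quasiconformal homeomorphism, e.g., by a bi-Lipschitz one.
\item[(iii)] $f$ preserves a measurable bounded conformal structure.
\item[(iv)] The linear maps $Df^n(x),\ n\ge0$, have bounded dilatation for one point $x$ whose forward orbit is dense.
\end{enumerate}
If these conditions hold, then every conjugacy between $f$ and $R_\alpha$ is smooth, and every invariant measurable conformal structure agrees almost everywhere with a smooth flat one.
\end{corollary}

For $d\ge3$, the absence of the Measurable Riemann Mapping Theorem is pointed out in~\cite[Section~5]{Me21} as the obstacle to using measurable conformal structures. The proofs below do not use that theorem. The last statement of Corollary~\ref{C:char} shows that, in the present setting, invariant structures are integrable in all dimensions.

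Our hypothesis concerns the whole torus. A.~Norton and D.~Sullivan also asked about maps that have wandering domains and preserve a measurable bounded conformal structure only on the minimal set; see~\cite[Question~1.4]{Me21}. We do not settle that question.

\subsection{Growth of iterates and commuting automorphisms}
If the first derivatives of the iterates $f^n$ are bounded, the chain rule bounds their derivatives of order $s$ by a multiple of $n^{s-1}$. The main step toward Theorem~\ref{T:main} replaces this exponent by $1+\eps$, for all $s$. It requires no Diophantine condition.

\begin{theorem}\label{T:growth}
Let $s>2$ be a non-integer, and let $f\in\Diff^s(\T^d),\ d\ge2$, be homotopic to the identity and preserve a measurable bounded conformal structure. Assume that $f$ has a rotation vector $\alpha$ with $R_\alpha$ minimal. Then for each $\eps>0$ there exists $C>0$ such that
$$
\|F^n-\id-n\alpha\|_{\mathcal C^s}\le C|n|^{1+\eps},\quad n\in\Z.
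$$
If $f\in\Diff^\infty(\T^d)$, then some sequence of iterates $f^{q_j},\ q_j\to\infty$, converges to the identity in the $\mathcal C^\infty$ topology.
\end{theorem}

For commuting maps a joint Diophantine condition is enough. On the circle this was proved by J.~Moser~\cite{Mo90} near rotations, and by B.~Fayad and K.~Khanin~\cite{FK09} globally. A generalization of Theorem~\ref{T:main} is the following.

\begin{theorem}\label{T:comm}
Let $f_1,\dots,f_p\in\Diff^s(\T^d),\ d\ge2$, commute and be homotopic to the identity. Assume that each $f_j$ preserves a measurable bounded conformal structure, and that their rotation vectors satisfy
\begin{equation}\label{E:Dioph}
\max_{1\le j\le p}\|m\cdot\alpha_j\|_\Z\ge\gamma|m|^{-\tau},\quad m\in\Z^d\setminus\{0\},
\end{equation}
for some $\gamma,\tau>0$. If $s>\max\{2,\tau+1\}$, then there is a diffeomorphism $h$, of class $\mathcal C^r$ for every $r<s-\tau$, with $h\circ f_j=R_{\alpha_j}\circ h$ for all $j$.
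\end{theorem}

The proofs go as follows. Sections~\ref{S:Top} and~\ref{S:Conf} produce a topological conjugacy and a \emph{continuous} invariant conformal structure. The first is an application of normal families. The second uses the circumcenter construction of D.~Sullivan~\cite{Su81} and P.~Tukia~\cite{Tu80}, and it is a case of a theorem of D.~Coronel, A.~Navas, and M.~Ponce~\cite{CNP13}. We include both arguments since they are short. Continuity of the structure makes all iterates uniformly close to affine maps at small scales, much like the symmetric maps of~\cite{GS92}. This is shown in Section~\ref{S:Tangent}.

The new step is in Section~\ref{S:Growth}. When nearly affine maps are composed, their highest derivatives essentially add. Passing to a scale $L$ times smaller divides these derivatives by $L^{s-1}$, and so it pays for about $L^{s-1}$ compositions. Near-affinity does not have to be recovered from this estimate, because quasiconformality supplies it at every step. Iterations of this type are familiar from elliptic regularity~\cite{Ca63,Ca89}. Finally, in Section~\ref{S:Proofs}, the growth bound is converted into smoothness by averaging iterates and interpolating, as in~\cite{He79}.

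\section{Quasiconformal maps and H\"older spaces}\label{S:Prelim}

\noindent
Throughout, $d\ge2$, and $B$ is the closed Euclidean unit ball of $\R^d$. Functions on $\T^d$ are identified with $\Z^d$-periodic functions on $\R^d$. The letter $C$ denotes constants that may change from line to line.

The \emph{dilatation} of an invertible linear map $A$ is $K(A)=\|A\|^d/|\det A|$. It satisfies
\begin{equation}\label{E:Dil}
K(AA')\le K(A)K(A'),\quad K(A^{-1})\le K(A)^{d-1}.
\end{equation}
An orientation preserving homeomorphism $g$ is $K$-\emph{quasiconformal} if $g\in W^{1,d}_{\rm loc}$ and $\|Dg\|^d\le K\det Dg$ almost everywhere. We use the following standard facts; see~\cite[Chapter~11]{He01}, \cite[Sections~21 and~37]{Va71}, and, for the Liouville Theorem, \cite{IM01}.

\begin{lemma}\label{L:QC}
{\rm(a)} There exist $C\ge1$ and $\beta\in(0,1]$, depending only on $d$ and $K$, such that every $K$-quasiconformal homeomorphism $g$ of $\R^d$ satisfies
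$$
\frac{|g(x)-g(y)|}{|g(x)-g(z)|}\le C\max\{t^\beta,t^{1/\beta}\},\quad t=\frac{|x-y|}{|x-z|}.
$$

{\rm(b)} A sequence of $K$-quasiconformal homeomorphisms $g_j$ of $\R^d$ with $g_j(0)=0$ and $|g_j(e_1)|=1$ has a subsequence that converges locally uniformly to a $K$-quasiconformal homeomorphism.

{\rm(c)} If quasiconformal homeomorphisms of $\R^d$ converge locally uniformly to a homeomorphism $g$, and their dilatations on each ball tend to $1$, then $g$ is a Euclidean similarity.
\end{lemma}

Let $X$ be the space of positive definite symmetric $d\times d$ matrices of determinant 1, with its symmetric space metric $d_X$. An invertible matrix $A$ acts on $X$ by the isometry
$$
A^*S=|\det A|^{-2/d}A^tSA.
$$
A set of matrices $A$ has bounded dilatation if and only if the points $A^*I$ form a bounded set. The space $X$ is proper and non-positively curved: the midpoint $S$ of $S_1$ and $S_2$ satisfies
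\begin{equation}\label{E:CAT}
d_X(S,S')^2\le\tfrac12d_X(S_1,S')^2+\tfrac12d_X(S_2,S')^2-\tfrac14d_X(S_1,S_2)^2
\end{equation}
for all $S'\in X$. Each non-empty bounded subset of $X$ lies in a unique closed ball of least radius. Its center and radius are the \emph{circumcenter} and \emph{circumradius} of the set. See~\cite[Chapters~II.2 and~II.10]{BH99}.

A \emph{measurable bounded conformal structure} is an essentially bounded measurable map $c\colon\T^d\to X$. A diffeomorphism $f$ \emph{preserves} $c$ if
$$
Df(x)^*c(f(x))=c(x)
$$
almost everywhere. In this case $K(Df^n(x))$ is bounded by a constant independent of $n\in\Z$, for almost every $x$, and so for all $x$ by continuity. A diffeomorphism with this last property is called \emph{uniformly quasiconformal}.

If $s=k+\theta$ with $k$ an integer and $0<\theta<1$, then $\mathcal C^s$ consists of $\mathcal C^k$ maps $u$ for which the H\"older seminorm $[D^ku]_\theta$ is finite. On $\T^d$ and on $B$ one has
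\begin{equation}\label{E:Interp}
\|u\|_{\mathcal C^r}\le C\|u\|_{\mathcal C^0}^{1-r/s}\|u\|_{\mathcal C^s}^{r/s},\quad 0<r<s,
\end{equation}
and $\|u\|_{\mathcal C^s}\le C(\|u\|_{\mathcal C^0}+[D^ku]_\theta)$; see~\cite[Appendix~A]{Ho76}.

\section{Topological linearization}\label{S:Top}

\noindent
From here through Section~\ref{S:Growth}, $f_1,\dots,f_p$ are commuting uniformly quasiconformal diffeomorphisms of $\T^d$ homotopic to the identity. Their lifts are $F_1,\dots,F_p$, with rotation vectors $\alpha_1,\dots,\alpha_p$. We assume that the group
\begin{equation}\label{E:Dense}
\Z^d+\Z\alpha_1+\dots+\Z\alpha_p
\end{equation}
is dense in $\R^d$. This follows from~\eqref{E:Dioph}, because then no non-trivial character of $\T^d$ annihilates all $\alpha_j$. Let $\cG$ be the group generated by $F_1,\dots,F_p$ and the integer translations. By~\eqref{E:Dil}, all elements of $\cG$ are $K$-quasiconformal with the same $K$.

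Suppose that a $K$-quasiconformal homeomorphism $g$ commutes with the integer translations. Then $|g(x+e_1)-g(x)|=1$, and Lemma~\ref{L:QC}(a) gives
\begin{equation}\label{E:Holder}
|g(x)-g(y)|\le C|x-y|^\beta,\quad |x-y|\le\sqrt d.
\end{equation}
In particular, the oscillation of the periodic map $g-\id$ is bounded by a constant that depends only on $d$ and $K$.

This implies that $\cG$ is abelian. Indeed, $F_iF_jF_i^{-1}=F_j+m$ for some $m\in\Z^d$, and so $F_iF_j^nF_i^{-1}=F_j^n+nm$. The left-hand side differs from $F_j^n$ by an amount bounded independently of $n$. Hence $m=0$.

\begin{proposition}\label{P:Top}
There exists a homeomorphism $H$ of $\R^d$, commuting with the integer translations, such that the maps
$$
\Phi_t(x)=H(H^{-1}(x)+t),\quad t\in\R^d,
$$
satisfy $\Phi_{\alpha_j}=F_j$. Each $\Phi_t$ is $K$-quasiconformal and is a uniform limit of elements of $\cG$.
\end{proposition}
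\begin{proof}
Let $G$ be the closure of $\cG$ in the metric $\sup|g-g'|$. We apply~\eqref{E:Holder} and Lemma~\ref{L:QC}(b) to the elements of $\cG$ and their inverses. It follows that $G$ is an abelian topological group of $K$-quasiconformal homeomorphisms, and that $\overline G=G/\Z^d$ is compact.

The bound on oscillation gives $|gg'(0)-g(0)-g'(0)|\le C$ for $g,g'\in G$. Therefore $\rho(g)=\lim g^n(0)/n$ exists, and $|\rho(g)-g^n(0)/n|\le C/n$. Thus $\rho\colon G\to\R^d$ is a continuous homomorphism with $\rho(F_j)=\alpha_j$, and
\begin{equation}\label{E:Dev}
|g(x)-x-\rho(g)|\le C,\quad g\in G,\ x\in\R^d.
\end{equation}
The induced homomorphism $\overline G\to\T^d$ has dense image by~\eqref{E:Dense}, and so it is onto.

By Pontryagin duality, $\Z^d$ embeds in the character group of $\overline G$. Since $\R^d$ is divisible, the inclusion $\Z^d\subset\R^d$ extends to a homomorphism from this character group to $\R^d$. Its dual is a continuous homomorphism $\R^d\to\overline G$ whose composition with $\overline G\to\T^d$ is the standard projection. We lift it through the covering $G\to\overline G$ to a continuous homomorphism $t\mapsto\Phi_t\in G$. Then $\rho(\Phi_t)=t$.

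Set $H(t)=\Phi_t(0)$. By~\eqref{E:Dev}, this continuous map is at bounded distance from the identity. Hence it is proper and onto. If $g\in G$ fixes $0$, then it fixes every point $\Phi_t(0)$ because $G$ is abelian, and so $g=\id$. Consequently, every $g\in G$ equals some $\Phi_t$, and necessarily $t=\rho(g)$. For the same reason $H$ is injective. Thus $H$ is a homeomorphism with $\Phi_t(H(u))=H(u+t)$. For $t\in\Z^d$ the map $\Phi_t$ is the translation by $t$, and so $H$ commutes with it.
\end{proof}

We keep the notation $G=\{\Phi_t\colon t\in\R^d\}$. This group acts on $\R^d$ transitively and freely, and all orbits of $\cG$ are dense.

\section{A continuous invariant conformal structure}\label{S:Conf}

\begin{proposition}\label{P:Cont}
There exists a continuous map $c\colon\T^d\to X$ such that $Dg(x)^*c(g(x))=c(x)$ for all $g\in\cG$ and all $x$.
\end{proposition}
\begin{proof}
Let $E$ be the closure in $\T^d\times X$ of the set of pairs $(x,Dg(x)^*I)$, where $x\in\T^d$ and $g\in\cG$. It is compact. Its fibers $E_x\subset X$ are non-empty, and the chain rule gives
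$$
Dg(x)^*E_{g(x)}=E_x,\quad g\in\cG.
$$
Let $c(x)$ and $\varrho(x)$ be the circumcenter and the circumradius of $E_x$. Both are invariant under $\cG$, and it remains to prove that $c$ is continuous.

Given $x$ and $\eps>0$, compactness of $E$ implies that $E_y$ lies in the $\eps$-neighborhood of $E_x$ for all $y$ close to $x$. Thus $\varrho$ is upper semicontinuous. The sets $\{\varrho\ge a\}$ are then closed and invariant, and so $\varrho$ is constant.

For $y$ as above, $E_y$ lies within distance $\varrho+\eps$ of both $c(x)$ and $c(y)$. Some point of $E_y$ is at distance at least $\varrho$ from the midpoint of $c(x)$ and $c(y)$. Hence~\eqref{E:CAT} gives
$$
\varrho^2\le(\varrho+\eps)^2-\tfrac14d_X(c(x),c(y))^2,
$$
and continuity follows.
\end{proof}

We write $L(x)=c(x)^{1/2}$ and $|z|_x=|L(x)z|$. The map $L$ is continuous and periodic, and
\begin{equation}\label{E:Conformal}
K\left(L(g(x))\,Dg(x)\,L(x)^{-1}\right)=1,\quad g\in\cG,\ x\in\R^d.
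\end{equation}
We fix $\kappa=(\sup\|L\|\cdot\sup\|L^{-1}\|)^2\ge1$.

\section{Tangent maps}\label{S:Tangent}

\noindent
In this section we describe the elements of $G$ at small scales. All statements are uniform over $G$.

\begin{lemma}\label{L:Blowup}
Let $g_j\in G,\ x_j\in\R^d$, and $r_j\to0$, with $r_j>0$. After passing to a subsequence, $x_j\to x$ and $g_j(x_j)\to y$ in $\T^d$, and there are numbers $\lambda_j>0$ such that
$$
\frac{g_j(x_j+r_jz)-g_j(x_j)}{\lambda_jr_j}\to Az
$$
locally uniformly in $z$. Here $A$ is linear and $|Az|_y=|z|_x$.
\end{lemma}
\begin{proof}
Since $\cG$ is dense in $G$, we may assume that $g_j\in\cG$. Choose $\lambda_j$ so that the displayed maps send $e_1$ to unit vectors. By Lemma~\ref{L:QC}(b), a subsequence of them converges to a homeomorphism $A$ that fixes $0$. We may also assume that $x_j$ and $g_j(x_j)$ converge in $\T^d$.

For each $R>0$, the diameter of $g_j(x_j+r_jRB)$ tends to $0$ by~\eqref{E:Holder}. Compose the displayed maps with $L(y)$ on the left and with $L(x)^{-1}$ on the right. By~\eqref{E:Conformal} and continuity of $L$, the dilatations of the resulting maps on each ball tend to $1$. Lemma~\ref{L:QC}(c) shows that $L(y)AL(x)^{-1}$ is a linear similarity. Multiplying all $\lambda_j$ by a constant, we make it orthogonal.
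\end{proof}

An element with small displacement looks like a translation at the scale of that displacement.

\begin{lemma}\label{L:Transl}
In Lemma~\ref{L:Blowup}, assume that $|g_j(x_j)-x_j|\le Cr_j$. Then a subsequence of the maps
$$
\phi_j(z)=\frac{g_j(x_j+r_jz)-x_j}{r_j}
$$
converges locally uniformly to a translation.
\end{lemma}
\begin{proof}
In this case $y=x$. Along a subsequence,
$$
\phi_j(z)=\phi_j(0)+\lambda_j(Az+o(1))
$$
locally uniformly, where $A$ is an isometry of the norm $|\cdot|_x$, the points $\phi_j(0)$ converge, and $\lambda_j\to\lambda\in[0,\infty]$.

Suppose that $\lambda\ne1$. We have $|z-\lambda_jAz|_x\ge|1-\lambda_j|\,|z|_x$. Therefore, on a fixed large sphere and for all large $j$, the map $z\mapsto z-\phi_j(z)$ is homotopic in $\R^d\setminus\{0\}$ to the invertible linear map $I-\lambda_jA$. So $\phi_j$ has a fixed point. Since $G$ acts freely, $\phi_j=\id$ for all large $j$, which contradicts $\lambda\ne1$. Thus $\lambda=1$, and $\phi_j$ converges to an affine isometry $\phi$ of the norm $|\cdot|_x$.

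Now fix $z\in\R^d$ and choose $g_j'\in G$ with $g_j'(x_j)=x_j+r_jz$. By what was just proved, the corresponding maps $\phi_j'$ converge along a further subsequence to an isometry $\phi'$ of the same norm. It commutes with $\phi$, and $\phi'(0)=z$. Hence
$$
|\phi(z)-z|_x=|\phi'(\phi(0))-\phi'(0)|_x=|\phi(0)|_x.
$$
An affine map with bounded displacement is a translation.
\end{proof}

\begin{lemma}\label{L:Doubling}
Uniformly in $x\in\R^d$, one has
\begin{equation}\label{E:Doubling}
\frac{|\Phi_{2t}(x)-x|}{|\Phi_t(x)-x|}\to2\quad{\rm as}\ t\to0.
\end{equation}
Consequently, for each $\eps>0$ there exists $C$ such that
\begin{equation}\label{E:Displ}
C^{-1}|t|^{1+\eps}\le|\Phi_t(x)-x|\le C|t|^{1-\eps},\quad 0<|t|\le1.
\end{equation}
In particular, $H$ is of class $\mathcal C^r$ for every $r<1$.
\end{lemma}
\begin{proof}
Let $t_j\to0,\ t_j\neq0$, and let $x_j$ be arbitrary. We apply Lemma~\ref{L:Transl} with $g_j=\Phi_{t_j}$ and $r_j=|\Phi_{t_j}(x_j)-x_j|$. Along a subsequence, $\phi_j$ converges to the translation by a unit vector, and so $|\phi_j(\phi_j(0))|\to2$. This proves~\eqref{E:Doubling}.

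For any $t_0>0$, the displacement $|\Phi_t(x)-x|$ is bounded above and below by positive constants when $t_0\le|t|\le1$. Repeated use of~\eqref{E:Doubling} now gives~\eqref{E:Displ}. The last statement holds because $H(u+t)-H(u)=\Phi_t(x)-x$ for $x=H(u)$.
\end{proof}

The elements of $G$ need not be uniformly Lipschitz a priori. We therefore rescale them by radii that are adapted to the action. For $i\ge0$, let
$$
r_i(x)=|\Phi_{2^{-i}e_1}(x)-x|.
$$
For $g\in G$ and $x\in\R^d$, define
$$
g_{x,i}(z)=\frac{g(x+r_i(x)z)-g(x)}{r_i(g(x))}.
$$
These maps fix $0$ and satisfy
\begin{equation}\label{E:Cocycle}
(g'g)_{x,i}=g'_{g(x),i}\circ g_{x,i}.
\end{equation}

\begin{lemma}\label{L:Affine}
For each $\delta>0$ and all sufficiently large $i$ the following holds. For every $g\in G$ and $x\in\R^d$ there is a linear map $A$ with $\|A\|\le\kappa$ and $\|g_{x,i}-A\|_{\mathcal C^0(B)}\le\delta$.
\end{lemma}
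\begin{proof}
Since $g$ commutes with $\Phi_{2^{-i}e_1}$, the map $g_{x,i}$ sends the unit vector $(\Phi_{2^{-i}e_1}(x)-x)/r_i(x)$ to a unit vector.

Consider any sequence of maps $g_{x,i}$ with $i\to\infty$. By Lemma~\ref{L:Blowup}, a subsequence of them, multiplied by suitable positive numbers, converges to a linear map $A$ with $\|A\|\|A^{-1}\|\le\kappa$. By the preceding paragraph, these numbers stay bounded away from $0$ and $\infty$. So a further subsequence of the maps $g_{x,i}$ themselves converges to a multiple of $A$ that sends some unit vector to a unit vector. This limit has norm at most $\kappa$, and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{T:growth}}\label{S:Growth}

\noindent
We now assume in addition that $f_1,\dots,f_p$ are of class $\mathcal C^s$, where $s=k+\theta,\ k\ge2$, and $0<\theta<1$. For $g\in\cG$, let
$$
\omega_i(g)=\sup_{x\in\R^d}[D^kg_{x,i}]_{\theta,B}.
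$$
The next lemma is the main estimate of the paper. The essential point is that its constant $C_0$ does not depend on $M$.

\begin{lemma}\label{L:Comp}
Let $C_0=2(4\kappa)^{s+1}$, and let $\ell$ and $M$ be positive integers with $2^\ell\ge4\kappa$. The following holds for all sufficiently large $i$. If $g_1,\dots,g_M\in\cG$ satisfy $\omega_i(g_m)\le1$ for all $m$, then
$$
\omega_{i+\ell}(g_M\cdots g_1)\le C_0M2^{-\ell(s-1)}.
$$
\end{lemma}
\begin{proof}
Below, $o(1)$ denotes a quantity that tends to $0$ as $i\to\infty$, with $\ell$ and $M$ fixed, uniformly in the maps and points involved. Fix $x_0\in\R^d$ and set
$$
x_m=g_m(x_{m-1}),\quad u_m=(g_m)_{x_{m-1},i},\quad v_m=u_m\circ\dots\circ u_1,\quad v_0=\id.
$$

Lemma~\ref{L:Affine} gives linear maps $A_m$ with $\|A_m\|\le\kappa$ and $\|u_m-A_m\|_{\mathcal C^0(B)}=o(1)$. Also, $[D^k(u_m-A_m)]_{\theta,B}\le1$. By~\eqref{E:Interp}, on $B$ we have
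\begin{equation}\label{E:Small}
Du_m=A_m+o(1),\qquad D^ju_m=o(1),\quad 2\le j\le k.
\end{equation}

By~\eqref{E:Cocycle}, each composition $u_b\circ\dots\circ u_a,\ a\le b$, is the rescaling of a single element of $\cG$. So Lemma~\ref{L:Affine} applies to it as well, with the same $\kappa$. This has two consequences. First, every $v_m$ maps the ball $B'=(2\kappa)^{-1}B$ into $B$. Second, on the ball $(2\kappa)^{-M}B$ this composition equals $A_b\cdots A_a+o(1)$, and hence
\begin{equation}\label{E:Prod}
\|A_b\cdots A_a\|\le\kappa+o(1).
\end{equation}

For $z\in B'$, the chain rule gives
$$
D^kv_M(z)=\sum_{m=1}^MW_m(z)\,D^ku_m(v_{m-1}(z))\big[Dv_{m-1}(z),\dots,Dv_{m-1}(z)\big]+Q(z).
$$
Here
$$
W_m(z)=Du_M(v_{M-1}(z))\cdots Du_{m+1}(v_m(z)),
$$
and $Q$ is a polynomial, depending only on $d,k$, and $M$, in the derivatives $D^ju_m(v_{m-1}(z))$ with $1\le j\le k-1$.

By~\eqref{E:Small} and~\eqref{E:Prod}, the norms of $W_m$ and $Dv_{m-1}$ on $B'$ are at most $2\kappa$. When one of $W_m,\ Dv_{m-1}$, or $Q$ is differentiated, every resulting term contains a derivative of some $u_{m'}$ of order between $2$ and $k$, and its other factors are bounded. Thus these three functions have Lipschitz constants $o(1)$ on $B'$. Finally, $D^ku_m\circ v_{m-1}$ is bounded, and its H\"older seminorm on $B'$ is at most $(2\kappa)^\theta$. We conclude that, for large $i$,
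\begin{equation}\label{E:Sum}
[D^kv_M]_{\theta,B'}\le M(2\kappa)^{1+k+\theta}+o(1)\le2M(2\kappa)^{s+1}.
\end{equation}

It remains to change the scale. For $g=g_M\cdots g_1$ we have
$$
g_{x_0,i+\ell}(z)=\sigma'v_M(\sigma z),\qquad \sigma=\frac{r_{i+\ell}(x_0)}{r_i(x_0)},\quad \sigma'=\frac{r_i(x_M)}{r_{i+\ell}(x_M)}.
$$
For large $i$, \eqref{E:Doubling} gives $\sigma\le2^{1-\ell}\le(2\kappa)^{-1}$ and $\sigma'\le2^{\ell+1}$. Hence
$$
[D^kg_{x_0,i+\ell}]_{\theta,B}\le\sigma'\sigma^s[D^kv_M]_{\theta,B'}\le2^{s+1}2^{-\ell(s-1)}[D^kv_M]_{\theta,B'},
$$
and the lemma follows from~\eqref{E:Sum}.
\end{proof}

For $n=(n_1,\dots,n_p)\in\Z^p$, we write
$$
F^n=F_1^{n_1}\cdots F_p^{n_p},\quad \alpha(n)=\sum_jn_j\alpha_j,\quad |n|=\sum_j|n_j|.
$$

\begin{proposition}\label{P:Growth}
For each $\eps>0$ there exists $C$ such that
$$
\|F^n-\id-\alpha(n)\|_{\mathcal C^s}\le C|n|^{1+\eps},\quad n\in\Z^p.
$$
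\end{proposition}
\begin{proof}
Fix $\ell$ so large that $2^\ell\ge4\kappa$ and the integer $M=\lfloor2^{\ell(s-1)}/C_0\rfloor$ satisfies
$$
M\ge2,\quad 2^{\ell(s-1)}\le M^{1+\eps}.
$$

Let $g$ be one of the maps $F_j^{\pm1}$. It is bi-Lipschitz and commutes with $G$, so $r_i(g(x))\ge r_i(x)/C$. Therefore $\omega_i(g)\le C\sup r_i^{s-1}$, which tends to $0$. Choose $i_0$ so that $\omega_{i_0}(F_j^{\pm1})\le1$ for all $j$ and Lemma~\ref{L:Comp} holds for all $i\ge i_0$.

If $|n|\le M^{m+1}$, then $F^n$ is a product of $M$ maps $F^{n'}$ with $|n'|\le M^m$. Since $C_0M2^{-\ell(s-1)}\le1$, induction on $m$ gives
\begin{equation}\label{E:Induct}
\omega_{i_0+m\ell}(F^n)\le1\quad{\rm whenever}\ |n|\le M^m.
\end{equation}

Given $n\ne0$, take the least $m\geq0$ with $|n|\le M^m$, and set $i=i_0+m\ell$ and $g=F^n$. Then
\begin{equation}\label{E:Scale}
2^{i(s-1)}\le C|n|^{1+\eps}.
\end{equation}
By~\eqref{E:Induct} and Lemma~\ref{L:Affine}, the norms $\|g_{x,i}\|_{\mathcal C^s(B)}$ are bounded independently of $n$ and $x$. Let $r_-$ and $r_+$ be the minimum and the maximum of $r_i$. Undoing the rescaling, we get $|D^jg|\le Cr_+r_-^{-j}$ for $1\le j\le k$, and
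$$
|D^kg(x)-D^kg(y)|\le Cr_+r_-^{-s}|x-y|^\theta
$$
for $|x-y|\le r_-$. The last inequality also holds for $|x-y|>r_-$, by the bound on $|D^kg|$. Now~\eqref{E:Dev} and~\eqref{E:Displ} give
$$
\|g-\id-\alpha(n)\|_{\mathcal C^s}\le C+Cr_+r_-^{-s}\le C2^{i(s-1)+i\eps(s+1)}.
$$
By~\eqref{E:Scale}, this is at most $C|n|^{1+\eps'}$, where $\eps'\to0$ as $\eps\to0$.
\end{proof}

The first statement of Theorem~\ref{T:growth} is the case $p=1$. For the second, Dirichlet's theorem gives arbitrarily large integers $q$ and vectors $m\in\Z^d$ with $|q\alpha-m|\le Cq^{-1/d}$. The map $F^q-m$ equals $\Phi_{q\alpha-m}$. By~\eqref{E:Displ} and Proposition~\ref{P:Growth},
$$
\|F^q-m-\id\|_{\mathcal C^0}\le Cq^{-1/(2d)},\qquad \|F^q-m-\id\|_{\mathcal C^s}\le C_sq^2
$$
for every non-integer $s>2$. Given $r$, we apply~\eqref{E:Interp} with $s$ large and conclude that $F^q-m\to\id$ in $\mathcal C^r$.
\qed

\section{Proofs of Theorems~\ref{T:main} and~\ref{T:comm}}\label{S:Proofs}

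\noindent
Since $\tau\ge d\ge2$ for a single vector, Theorem~\ref{T:main} is the case $p=1$ of Theorem~\ref{T:comm}. We prove the latter. It is enough to treat finite non-integer $s$, because $s$ may be replaced by any smaller admissible number.

Let $H$ be the homeomorphism from Proposition~\ref{P:Top}. Set $h=H^{-1}$ and $\psi=H-\id$. The map $\psi$ is periodic, $h\circ F_j=h+\alpha_j$, and
\begin{equation}\label{E:Orbit}
F^n(x)-\alpha(n)=h(x)+\psi(h(x)+\alpha(n)).
\end{equation}

\begin{lemma}\label{L:Boot}
If $H$ is of class $\mathcal C^r$ for some $r>0$, then $h$ is of class $\mathcal C^{r'}$ for every $r'<sr/(\tau+r)$.
\end{lemma}
\begin{proof}
Fix a small $\eps>0$ and an integer $a$, to be chosen below. Let $w_N$ be the $a$-fold convolution of the uniform probability measure on $\{0,\dots,N-1\}^p$. Define
$$
h_N=\sum_{n\in\Z^p}w_N(n)\,(F^n-\alpha(n)).
$$
Proposition~\ref{P:Growth} gives
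\begin{equation}\label{E:High}
\|h_N-\id\|_{\mathcal C^s}\le CN^{1+\eps}.
\end{equation}

By~\eqref{E:Orbit}, we have $h_N=h+(S_N\psi)\circ h$, where
$$
S_N\psi(u)=\sum_nw_N(n)\,\psi(u+\alpha(n)).
$$
The operator $S_N$ does not increase the supremum norm. It multiplies the Fourier coefficient of index $m\ne0$ by a number of modulus
$$
\prod_{j=1}^p\left|\frac1N\sum_{l=0}^{N-1}e^{2\pi i\,l\,m\cdot\alpha_j}\right|^a\le\left(\frac{|m|^\tau}{2\gamma N}\right)^a,
$$
where we used~\eqref{E:Dioph}.

Let $\bar\psi$ be the mean value of $\psi$, and let $J=N^{(1-\eps)/\tau}$. By Jackson's theorem, $\psi-\bar\psi$ is within $CJ^{-r}$ of a trigonometric polynomial with zero mean, bounded coefficients, and frequencies $|m|\le J$. Therefore
$$
\|S_N\psi-\bar\psi\|_{\mathcal C^0}\le CJ^{-r}+CJ^dN^{-a\eps}.
$$
We choose $a$ so that $a\eps\ge(d+r)/\tau$. Then
\begin{equation}\label{E:Low}
\|h_N-h-\bar\psi\|_{\mathcal C^0}\le CN^{-(1-\eps)r/\tau}.
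\end{equation}

Interpolation between~\eqref{E:High} and~\eqref{E:Low} gives $\|h_{2N}-h_N\|_{\mathcal C^{r'}}\le CN^{-\nu}$, where
$$
\nu=(1-\eps)\frac r\tau\left(1-\frac{r'}s\right)-(1+\eps)\frac{r'}s.
$$
If $r'<sr/(\tau+r)$ and $\eps$ is small, then $\nu>0$. So the sequence $h_{2^j}-\id$ converges in $\mathcal C^{r'}$. By~\eqref{E:Low}, its limit is $h+\bar\psi-\id$.
\end{proof}

\begin{lemma}\label{L:Inverse}
If $h$ is of class $\mathcal C^{r}$ with $r>1$, then so is $H$.
\end{lemma}
\begin{proof}
We have $Dh(g(x))Dg(x)=Dh(x)$ for $g\in\cG$. Thus the closed set where $Dh$ is singular is invariant under $\cG$. Since $h$ is onto, Sard's theorem shows that this set is not all of $\R^d$. The orbits of $\cG$ are dense, so it is empty. The lemma follows from the Inverse Function Theorem.
\end{proof}

Let $r_*$ be the supremum of all $r$ such that $H$ is of class $\mathcal C^r$. By Lemma~\ref{L:Doubling}, $r_*\ge1$. Suppose that $r_*<s-\tau$. Then $sr_*/(\tau+r_*)>r_*$, and we can choose $r$ and $r'$ with
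$$
r<r_*<r'<\frac{sr}{\tau+r}.
$$
Lemmas~\ref{L:Boot} and~\ref{L:Inverse} show that $H$ is of class $\mathcal C^{r'}$, a contradiction. Hence $r_*\ge s-\tau>1$. Applying Lemma~\ref{L:Boot} with $r$ close to $s-\tau$, we see that $h$, like $H$, is of class $\mathcal C^{r}$ for all $r<s-\tau$. Both maps descend to $\T^d$, and the proof is complete.
\qed

\begin{proof}[Proof of Corollary~\ref{C:char}]
Clearly, (i) implies (ii) and (iv).

Each of (ii) and (iv) implies that $f$ is uniformly quasiconformal. For (ii) this follows from~\eqref{E:Dil}. For (iv), the identity
$$
Df^n(f^m(x))=Df^{n+m}(x)\,Df^m(x)^{-1}
$$
and~\eqref{E:Dil} bound the dilatations of all $Df^n,\ n\ge0$, on a dense set, and hence everywhere. Negative $n$ are obtained by taking inverses. Proposition~\ref{P:Cont} then gives (iii). Finally, (iii) implies (i) by Theorem~\ref{T:main}.

Two conjugacies between $f$ and $R_\alpha$ differ by a homeomorphism that commutes with $R_\alpha$. By minimality, such a homeomorphism is a translation. So if one conjugacy is smooth, all of them are.

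A smooth conjugacy carries an invariant measurable conformal structure to a measurable map $\T^d\to X$ that is invariant under $R_\alpha$. By ergodicity, this map is constant almost everywhere.
\end{proof}

\section{An example}\label{S:Ex}

\noindent
A standard skew product shows that the conclusion of Theorem~\ref{T:main} cannot be improved in general.

\begin{proposition}\label{P:Ex}
Let $\tau>d$, and let $s>\tau+1$ be a non-integer. There exists $f$ satisfying the assumptions of Theorem~\ref{T:main} such that no conjugacy between $f$ and $R_\alpha$ is of class $\mathcal C^r$ with $r>s-\tau$.
\end{proposition}
\begin{proof}
Choose a number $a_1$ whose continued fraction denominators $q_j$ satisfy $C^{-1}q_j^\tau\le q_{j+1}\le Cq_j^\tau$. Then $a_1$ has type $\tau$, and $\|q_ja_1\|_\Z\le Cq_j^{-\tau}$. Since $\tau>d$, the Borel--Cantelli Lemma shows that $\alpha=(a_1,\dots,a_d)$ has type $\tau$ for almost every choice of $a_2,\dots,a_d$. Let
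$$
\chi(t)=\sum_jq_j^{\tau-s}\cos(2\pi q_jt),\qquad \varphi(t)=\chi(t+a_1)-\chi(t).
$$
The function $\chi$ is of class $\mathcal C^1$. The size of its Fourier coefficients shows that it is not of class $\mathcal C^r$ for any $r>s-\tau$. The series for $\varphi$ is lacunary, with coefficients $O(q_j^{-s})$, and so $\varphi$ is of class $\mathcal C^s$.

The diffeomorphism
$$
f(x)=x+\alpha+\varphi(x_1)e_2
$$
is conjugate to $R_\alpha$ by the $\mathcal C^1$-diffeomorphism $h(x)=x-\chi(x_1)e_2$. Therefore $f$ preserves a continuous conformal structure. Every other conjugacy differs from $h$ by a translation, and the proposition follows.
\end{proof}

The same construction shows that Theorem~\ref{T:main} fails without an arithmetic condition. Suppose that $R_\alpha$ is minimal and $\|q_ja_1\|_\Z\le q_j^{-j}$ for a lacunary sequence $(q_j)$, and give $\chi$ the coefficients $q_j^{-3/2}$. Then $f$ is smooth and uniformly quasiconformal, but its conjugacy to $R_\alpha$ is not of class $\mathcal C^2$.

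\end{document}
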